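# Homogenization of forced curvature flow and of nonconvex Hamilton–Jacobi equations in planar ergodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that mean curvature flow with positive Lipschitz forcing homogenizes in every stationary ergodic medium in the plane. No mixing, isotropy or Lions–Souganidis condition is assumed. The theorem covers a class of nonconvex, degenerate quasilinear Hamilton–Jacobi equations. The same argument gives homogenization of nonconvex equations, with or without viscosity, in space-time ergodic media in one space dimension. The proof adapts Slijepčević's approach to Frenkel–Kontorova chains through translation-invariant measures and tangencies between solutions.

## 1. Introduction

### 1.1. The problem and previous results

A planar curve whose normal velocity is $c(x)$ minus its curvature is described on large scales by

$$u^\varepsilon_t-\varepsilon\operatorname{tr}\Big[\Big(I-\frac{Du^\varepsilon\otimes Du^\varepsilon}{|Du^\varepsilon|^2}\Big)D^2u^\varepsilon\Big]+c\Big(\frac x\varepsilon\Big)|Du^\varepsilon|=0.\tag{1}$$

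Does (1) homogenize when $c>0$ is merely stationary and ergodic? The subadditive methods used for convex equations do not apply. The best previous results are the following.

* **Periodic media.** Lions and Souganidis [LS] proved homogenization in dimension $d$ when $\inf(c^2-(d-1)|Dc|)>0$. Caffarelli and Monneau [CM] showed that $c>0$ suffices for $d=2$, but not for $d\ge3$.
* **Finite range of dependence.** Armstrong and Cardaliaguet [AC] treated (1) under the Lions–Souganidis condition, together with other positively homogeneous nonconvex Hamiltonians. Feldman and Souganidis [FS] treated Hamiltonians with star-shaped sublevel sets. For $d=2$ and $\inf c>0$, Feldman [F] proved that flat fronts have an asymptotic speed. Fischer and Ingmanns [FI] allowed sparse obstacles in isotropic media.
* **Rotation-invariant laws.** Given uniform gradient bounds, Cardaliaguet and Souganidis [CS] obtained homogenization in probability under a condition like (H2) below.

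Fischer and Ingmanns [FI, §2.3] note the absence of any result for curvature-driven motion under general ergodicity assumptions. For nonconvex equations, homogenization can fail in planar ergodic media [Z, FS], even for quasiconvex viscous equations [J].

In one space dimension, nonconvex equations with *time-independent* ergodic coefficients homogenize [ATY, G, D, KY, J]. For *space-time* ergodic coefficients, the general theorems I know [KV, Sc, JST] require convexity.

### 1.2. New results

Fix $\Lambda\geq1$. Let $\Omega$ be the set of pairs $\omega=(\sigma,H)$, with $\sigma:S^1\times\mathbb R^2\to\mathbb R^{2\times2}$ and $H:\mathbb R^2\times\mathbb R^2\to\mathbb R$, that satisfy:

**(H1)** $|\sigma|\le\Lambda$, $\sigma$ is $\Lambda$-Lipschitz, $|H(0,x)|\le\Lambda$, and
$$|H(p,x)-H(q,y)|\le\Lambda|p-q|+\Lambda(1+|p|)|x-y|.$$

**(H2)** $H(\theta p,x)\le\theta H(p,x)$ for $0\le\theta\le1$.

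Under locally uniform convergence $\Omega$ is a compact metric space, and the translations $\tau_y$ act continuously on it. Let $\mathbb P$ be any translation-invariant ergodic probability measure on $\Omega$. Put $A=\sigma\sigma^T$ and
$$F[u]=-\operatorname{tr}\big(A(Du/|Du|,x)D^2u\big)+H(Du,x).$$
A solution of a Cauchy problem with datum $g$ means a continuous viscosity solution $u$ with $u-g$ bounded on bounded time intervals.

**Theorem A.** *Suppose that almost surely $H(p,x)\ge H_0(p)$, where $H_0$ is deterministic, continuous, and positive for $p\neq0$. Then there is a deterministic continuous $\bar H$ such that, almost surely, for every uniformly continuous $g$, the solution of*
$$u^\varepsilon_t-\varepsilon\operatorname{tr}\big(A(Du^\varepsilon/|Du^\varepsilon|,x/\varepsilon)D^2u^\varepsilon\big)+H(Du^\varepsilon,x/\varepsilon)=0,\qquad u^\varepsilon(0,\cdot)=g,$$
*converges locally uniformly on $[0,\infty)\times\mathbb R^2$ to the solution of*
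$$\bar u_t+\bar H(D\bar u)=0,\qquad\bar u(0,\cdot)=g.\tag{2}$$
*In particular, (1) homogenizes for every stationary ergodic $c$ with $0<c_{\min}\le c\le c_{\max}$ and $|Dc|\le\Lambda$.*

For (1), take $\sigma(e)=I-e\otimes e$ and $H=c(x)|p|$.

**Theorem B.** *Let $\sigma(t,x)$ and $H(p,t,x)$, with $p,t,x\in\mathbb R$, be jointly stationary and ergodic in $(t,x)$. Assume, with deterministic bounds, that $\sigma$ is bounded and Lipschitz, and that $H$ is bounded and Lipschitz on $[-R,R]\times\mathbb R^2$ for each $R$. Assume also that for some $\gamma>1$, $c,C>0$ and some deterministic locally Lipschitz $G$,*
$$|H_p|\le C(1+|p|^{\gamma-1}),\qquad pH_p-H\ge c|p|^\gamma-C,\qquad\sup_{t,x,\omega}|H-G(p)|=o(|p|^\gamma)\ \text{ as }|p|\to\infty.$$
*Then there is a deterministic continuous $\bar H$ such that, almost surely, for every uniformly continuous $g$, the problem*
$$u_t^\varepsilon-\varepsilon\sigma^2(t/\varepsilon,x/\varepsilon)u^\varepsilon_{xx}+H(u^\varepsilon_x,t/\varepsilon,x/\varepsilon)=0,\qquad u^\varepsilon(0,\cdot)=g,$$
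*has a unique solution, and this solution converges locally uniformly to the solution of (2).*

There is no restriction on the shape of $H$ for bounded $p$, and $\sigma$ may vanish. An example is $H=(p^2-1)^2+b(t,x)p+V(t,x)$.

Both theorems follow from a result on the discounted problem. For $p\in\mathbb R^2$ and $\delta\in(0,1)$, let $v_\delta$ be the bounded solution of
$$\delta v_\delta+F[V_\delta]=0\quad\text{in }\mathbb R^2,\qquad V_\delta=p\cdot x+v_\delta.\tag{3}$$

**Theorem C.** *Fix $p$. Suppose there are $m>0$ and $K\ge1$ such that, almost surely, $H(p,\cdot)\ge m$ and*
$$|V_\delta(x)-V_\delta(y)|\le K(1+|x-y|)\quad\text{for all }x,y,\delta.\tag{4}$$
*Then there is a constant $\bar H(p)$ such that, almost surely, $-\delta v_\delta(\cdot/\delta)\to\bar H(p)$ locally uniformly as $\delta\to0$.*

The dimensions are optimal. Theorem A fails in dimension three [CM], and Theorem B fails in two space dimensions [FS].

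Theorem A also applies to uniformly Lipschitz families of solutions when $H$ is positively homogeneous of degree greater than one, as in [AC]. One replaces $H$, outside a ball containing the gradients, by its 1-homogeneous extension.

### 1.3. The method

Slijepčević [Sl] studies driven Frenkel–Kontorova chains in two steps. First, he keeps only what is seen in a positive density of space-time windows, and describes it by translation-invariant measures. Second, he controls these measures through intersections of solutions, averaged over shifts. Tangencies cannot occur with positive density, so sliding invariant solutions until they touch gives global information.

We follow this scheme with the plane in place of space-time. Section 3 shows that in most windows $V_\delta$ looks affine, with a slope in a set $D$ of slopes of entire solutions. In Sections 4 and 5 we take two entire solutions whose slopes bound a gap of $D$, build a barrier from them, and slide it against $V_\delta$. If homogenization failed, averaging over the two shift parameters would give a positive density of tangencies with slopes outside $D$. This average replaces the intersection-counting Lyapunov function of [Sl].

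Other ingredients have precedents. Closed sets of realized slopes with gaps appear in [BGRS, KY], and correctors obtained as weak limits appear in [CS]. The contact-set estimate is in the spirit of Aleksandrov, Bakelman and Pucci. Lemma 4 extends an argument of [CM, F] to non-geometric equations.

## 2. Deterministic preliminaries

Differential inequalities are meant in the viscosity sense [CIL]. Subsolutions are upper semicontinuous and supersolutions are lower semicontinuous. Where a test function has zero gradient, the inequality is required for some unit vector in place of $Du/|Du|$. These notions are stable under half-relaxed limits and convergence of the coefficients. Write $\langle x\rangle=(1+|x|^2)^{1/2}$.

We need the following form of the standard comparison principle (cf. [GGIS]). It holds in one or two space dimensions, and the coefficients may also depend continuously on $t$.

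**Lemma 1.** *Assume (H1). Let $w$ be a subsolution and $v$ a supersolution of $u_t+F[u]=0$ for $0<t<T$, with $w(t,x)-v(t,y)\le C(1+|x-y|)$. The values $w=-\infty$ and $v=+\infty$ are allowed. Then*
$$w-v\le\lim_{r\downarrow0}\sup_{|x-y|\le r}\big(w(0,x)-v(0,y)\big).$$
*If $w$ or $v$ is Lipschitz in $x$, then (H1) is needed only on bounded sets of $p$.*

*Proof.* Otherwise, for some $\eta>0$, $\sup(w-v-\eta/(T-t))$ exceeds the right side. Let $M_{\alpha,\beta}$ be the maximum of
$$w(t,x)-v(t,y)-\frac{|x-y|^4}{4\alpha}-\beta\langle x\rangle-\frac\eta{T-t},$$
attained at $(t,x,y)$. We let $\beta\to0$ and then $\alpha\to0$. Since $|x-y|^4/(8\alpha)\le M_{2\alpha,\beta}-M_{\alpha,\beta}$, we have $|x-y|^4/\alpha\to0$. In particular $t>0$ eventually.

Put $\kappa=|x-y|^2/\alpha$ and $\xi=\kappa(x-y)$. The theorem on sums [CIL, Theorem 8.3] and (H1) give
$$\eta/T^2\le C\kappa\big(|e-e'|^2+|x-y|^2\big)+\Lambda(1+|\xi|)|x-y|+C\beta,$$
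where $e,e'$ are unit vectors in the directions of $\xi+\beta D\langle x\rangle$ and $\xi$. Now $\kappa=\alpha^{-1/3}|\xi|^{2/3}$ and $|e-e'|\le2\min(1,\beta/|\xi|)$. Hence $\kappa|e-e'|^2\le4\alpha^{-1/3}\beta^{2/3}$, and the right side tends to zero. This is a contradiction. In the Lipschitz case $\xi$ stays bounded. ∎

The same proof gives comparison for bounded sub- and supersolutions of (3), and for (2) with any continuous $\bar H$. Perron's method then gives a unique bounded continuous $v_\delta$. It is stationary, depends continuously on $\omega$, and satisfies
$$\inf H(p,\cdot)\le-\delta v_\delta\le\sup H(p,\cdot).\tag{5}$$

**Lemma 2.** *Suppose $w_t+F[w]\le\mu$ and $v_t+F[v]\ge\mu'$ in all of space-time. If $w(t,x)-v(t,y)\le C(1+|x-y|)$ and $(w-v)(0,0)>-\infty$, then $\mu'\le\mu$.*

*Proof.* Apply Lemma 1 to $w-\mu t$ and $v-\mu't$, starting at time $-T$. This gives $(w-v)(0,0)\le C-(\mu'-\mu)T$ for all $T>0$. ∎

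**Lemma 3 (descent).** *For $K',\gamma>0$ there is $\eta>0$ with the following property in every environment. Let $f,W$ be $K'$-Lipschitz, $|\mu|\le K'$ and $L\ge1/\eta$. Suppose that on $B_L(y)$ the function $f$ is within $K'$ of a supersolution of $F\ge\mu+\gamma$, and $W$ is within $K'$ of a subsolution of $F\le\mu$. Then*
$$\min_{\bar B_L(y)}(f-W)\le(f-W)(y)-\eta L.$$

*Proof.* We claim that for some $L_0$, the hypotheses on $B_{L_0}(y)$ force a decrease by at least $1$ within $\bar B_{L_0}(y)$.

If not, take counterexamples with $L_0\to\infty$. Translate $y$ to $0$ and normalize $f(0)=W(0)=0$. Along a subsequence the environments, the numbers $\mu$, and the functions $f,W$ converge. In the limit $f-W\ge-1$ on $\mathbb R^2$. The half-relaxed limits of the super- and subsolutions then contradict Lemma 2.

Now iterate the claim $\lfloor L/L_0\rfloor$ times and take $\eta=1/(2L_0)$. ∎

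**Lemma 4.** *Let $\omega\in\Omega$ satisfy $H(q,x)\ge c_0|q|-1/c_0$ for all $q,x$, where $c_0>0$. If $\inf H(p,\cdot)>0$, then (4) holds, with $K$ depending only on $\Lambda$, $c_0$ and an upper bound for $|p|$.*

*Proof.* Let $V=V_\delta-V_\delta(0)$. By translation it suffices to prove $V(x)\le K(1+|x|)$. By (5), there is $C_0$ such that
$$|D\varphi|\le C_0(1+\|D^2\varphi\|)\quad\text{at every local maximum of }V-\varphi,\ \varphi\in C^2.\tag{6}$$
Put $N=2C_0+|p|+1$ and $R=100C_0$.

Since $H(0,\cdot)\le0<-\delta v_\delta$, the function $V$ has no local minimum. So the component of $\{V<1\}$ containing $0$ is unbounded. It contains a polygonal path $\mathcal C\subset\bar B_R$ from $0$ to $\partial B_R$. Rotate coordinates so that the path ends at $(0,R)$. This does not affect (6).

Let $P=(2R,R/2)$. Since $N>|p|$, the function $V-N|x-P|$ attains its maximum $S$ at some point $x_*$. By (6), $|x_*-P|\le2C_0\le R/8$. It remains to bound $S$.

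Let $Q=(-2R,3R)\times(0,R)$, and let $U$ be the component of $Q\setminus\mathcal C$ containing $x_*$. The path crosses $Q$ from bottom to top within $\{|x_1|\le R\}$. Hence $\bar U$ does not meet the left side of $Q$. Set
$$\psi(x)=10N(x_1-2R)+200N(x_2-R/2)^2/R.$$
Since $|D\psi|\ge10N$ and $\|D^2\psi\|=400N/R$, (6) excludes a local maximum of $V-\psi$.

On the top, bottom and right sides of $Q$ we have $\psi\ge10NR$ and $V\le S+5NR$. On the other hand, $\psi(x_*)<5NR$ and $V(x_*)\ge S$. Therefore the maximum of $V-\psi$ over $\bar U$ is attained on $\mathcal C$, where $V<1$. This gives $S\le1+2\max_{\bar Q}|\psi|$. ∎

## 3. What is seen in a typical window

Assume the hypotheses of Theorem C. By (5), $-\delta v_\delta$ takes values in $I=[m,\Lambda(1+|p|)]$. Note also that $0<|p|\le K$.

Let $w$ be a scalar or vector-valued Lipschitz function on $\mathbb R^2$, and let $q$ be a linear map. Call $y$ an *$(L,\eta)$-regular point* if
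$$|w(y+z)-w(y)-qz|\le\eta\max(L,|z|)\quad\text{for all }z\in\mathbb R^2.$$
Call $w$ *regular with slope $q$* if, for each $\eta>0$, the upper density of the points that are not $(L,\eta)$-regular tends to $0$ as $L\to\infty$. Densities are taken along balls centred at $0$. A regular function satisfies $w(y)=qy+o(|y|)$. Translates and linear combinations of regular functions are regular.

A *coarse solution at level $\nu\in I$* is a $K$-Lipschitz function that is within $K$ of an entire subsolution of $F\le\nu$, and within $K$ of an entire supersolution of $F\ge\nu$. A *corrector* is a regular coarse solution.

Let $Y$ be the compact space of triples $(\omega,\nu,w)$, where $\omega\in\Omega$, $\nu\in I$, and $w$ is $K$-Lipschitz with $w(0)=0$. The plane acts continuously on $Y$ by
$$T_y(\omega,\nu,w)=(\tau_y\omega,\ \nu,\ w(\cdot+y)-w(y)).$$
By stability, the triples for which $w$ is a coarse solution at level $\nu$ in $\omega$ form a closed invariant set.

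Let $\Gamma(\omega)\subset\bar B_K\times I$ be the closure of the set of pairs (slope, level) of correctors in $\omega$. For an open set $O$, the event $\{\Gamma(\omega)\cap O\ne\emptyset\}$ is the projection of a Borel subset of $Y$, so it is $\mathbb P$-measurable. It is also translation invariant. Applying ergodicity to a countable base, we find a deterministic compact set $\Gamma$ with
$$\Gamma(\omega)=\Gamma\quad\text{almost surely}.\tag{7}$$

**Lemma 5.** *Under any invariant probability measure on $Y$, almost every $w$ is regular.*

*Proof.* Let $\tilde w$ be a fixed mollification of $w$. Then $D\tilde w$ is a bounded stationary field. By the multiparameter ergodic theorem, almost surely $D\tilde w(\cdot/\varepsilon)$ converges weakly in $L^2_{\rm loc}$ to a constant $q$, which is an invariant random variable. By Arzelà–Ascoli, $w(z)=q\cdot z+o(|z|)$.

Fix $\eta$. It follows that the events $N_L=\{0\text{ is not }(L,\eta)\text{-regular}\}$ decrease to a null set. By the ergodic theorem, the density of points that are not $(L,\eta)$-regular equals the conditional probability of $N_L$ given the invariant $\sigma$-field. This decreases to $0$ almost surely. Finally, take $\eta$ rational. ∎

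**Until the end of Section 5 we fix $\omega$** such that the hypotheses of Theorem C hold, (7) holds, and the law of $\tau_y\omega$ for $y$ uniform in $B_R$ converges weakly to $\mathbb P$ as $R\to\infty$. Almost every $\omega$ has these properties.

Define the Lipschitz envelope
$$f_\delta(x)=\inf_y\big(V_\delta(y)+K|x-y|\big).$$
It is $K$-Lipschitz, and $V_\delta-K\le f_\delta\le V_\delta$ by (4). Hence every sequence $\delta_n\to0$ has a subsequence along which, locally uniformly,
$$\delta_nf_{\delta_n}(x/\delta_n)\to p\cdot x-\ell(x),\qquad-\delta_nv_{\delta_n}(x/\delta_n)\to\ell(x).\tag{8}$$
Here $\ell$ is $2K$-Lipschitz with values in $I$.

Let $\mu^+$ and $\mu^-$ be the supremum and infimum of $\ell(x)$ over all such limits $\ell$ and all $x$. **Our goal is to prove $\mu^+=\mu^-$.** Define the compact set
$$D=\{q:(q,\nu)\in\Gamma\text{ for some }\nu\in[\mu^-,\mu^+]\}.$$
Call a function $f$ *$(L,\eta)$-flat at $y$* if, for some $q\in D$,
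$$\max_{|z|\le L}|f(y+z)-f(y)-q\cdot z|<\eta L.$$

**Lemma 6.** *Given a sequence as in (8) and $R>0$, there is a subsequence such that, for every $\eta>0$,*
$$\lim_{L\to\infty}\limsup_{n\to\infty}\ \delta_n^2\,\big|\{y\in B_{R/\delta_n}:f_{\delta_n}\text{ is not }(L,\eta)\text{-flat at }y\}\big|=0.\tag{9}$$
*Moreover, $p\in\operatorname{conv}D$ and $0\notin D$.*

*Proof.* Let $\lambda_n$ be the law of
$$\big(\tau_y\omega,\ -\delta_nv_{\delta_n}(y),\ f_{\delta_n}(\cdot+y)-f_{\delta_n}(y)\big),\qquad y\text{ uniform in }B_{R/\delta_n}.$$
Pass to a subsequence with weak limit $\lambda$.

A bounded change of $y$ changes the second coordinate by $O(\delta_n)$. Hence $\lambda$ is invariant and, by stability, supported on coarse solutions. Its first marginal is $\mathbb P$, and its levels lie in $[\mu^-,\mu^+]$. By Lemma 5 and (7), $\lambda$-almost every $w$ is a corrector with slope in $D$.

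The set of triples that are not $(L,\eta)$-flat at $0$ is closed, and its $\lambda$-measure therefore tends to $0$ as $L\to\infty$. The portmanteau theorem gives (9).

Let $e$ be a unit vector. The average of $(f_{\delta_n}(y+Le)-f_{\delta_n}(y))/L$ over $B_{R/\delta_n}$ tends to the average of $p\cdot e-\partial_e\ell$ over $B_R$. This equals $p\cdot e+O(1/R)$, because $\ell$ is bounded. By (9), $p\cdot e\le\max_{q\in D}q\cdot e+O(1/R)$. Letting $R\to\infty$ gives $p\in\operatorname{conv}D$.

Finally, the zero function satisfies $F[0]\le0$, while all levels are at least $m$. Apply Lemma 3 with $f$ a corrector and $W=0$, and let $L\to\infty$. This bounds the slopes of all correctors uniformly away from $0$. ∎

## 4. A sliding principle in the plane

This section involves no equation and no randomness. Its data are:

* a compact set $D\subset\bar B_K$, which defines flatness, where $K\geq 1$;
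* a compact convex polygon $\Delta$ with $D\cap\operatorname{int}\Delta=\emptyset$, and a ball $B_\rho(p)\subset\Delta$ with $|p|\le K$;
* a Lipschitz map $\Phi:\mathbb R^2\to\mathbb R^2$ that is regular with slope the identity;
* numbers $\delta_n\to0$ and $K$-Lipschitz functions $f_n$ with $\delta_nf_n(\cdot/\delta_n)\to\bar f$ locally uniformly;
* a closed ball $\mathcal B=\bar B_r(x_0)$, with dilates $\mathcal B_n=\mathcal B/\delta_n$, and a number $\eta_0>0$.

Call an edge of $\Delta$ *blocked* if, for each $L\ge1/\eta_0$ and all sufficiently large $n$,
$$\min_{\bar B_L(y)}(f_n-\xi\cdot\Phi)\le(f_n-\xi\cdot\Phi)(y)-\eta_0L$$
for every $y\in\mathcal B_n$ and every $\xi$ on the edge. Call an edge *remote* if both its endpoints lie on blocked edges and its outer unit normal $e$ satisfies $\xi\cdot e>4K$ along it.

**Proposition 7.** *Suppose that all edges of $\Delta$, except one edge $E$, are blocked or remote. Suppose also that (9) holds for $f_n$, with $\mathcal B_n$ in place of $B_{R/\delta_n}$. Then*
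$$\min_{x\in\mathcal B}\big(\bar f(x)-p\cdot x\big)<\bar f(x_0)-p\cdot x_0-\tau,\qquad\tau=\frac{\rho^2r}{8(\rho+K)}.$$

*Proof.* Suppose the conclusion fails.

**Step 1: reduction.** Let $h(z)=\max_{\xi\in\Delta}\xi\cdot z$, so that $h(z)\ge p\cdot z+\rho|z|$. Put $r'=2\tau/\rho$. For $|\zeta-x_0|\le r'$ define the Lipschitz function
$$\bar G(\zeta)=\min_{x\in\mathcal B}\big(\bar f(x)+h(\zeta-x)\big).$$
If $x$ is a minimizer, then
$$\bar f(x_0)+p\cdot(\zeta-x_0)-\tau+\rho|\zeta-x|\le\bar G(\zeta)\le\bar f(\zeta).\tag{10}$$
Consequently $|x-x_0|\le r'(3/2+2K/\rho)<r/2$.

Let $e_E$ be the outer unit normal of $E$. We will show that
$$e_E\cdot D\bar G\ge h(e_E)\quad\text{a.e. in }B_{r'}(x_0).\tag{11}$$
This implies $\bar G(x_0-r'e_E)\le\bar f(x_0)-r'p\cdot e_E-2\tau$, which contradicts (10).

**Step 2: contact points.** Let $K_1\ge1$ be a Lipschitz constant of $\Phi$, and let $R_\Delta=\max_\Delta|\xi|$. Fix a small $s>0$ with $sK_1\le\eta_0/2$. Let $\Delta_s$ be the set of points of $\Delta$ at distance at least $s$ from $E$ and from all blocked edges.

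Each point of $\Delta_s$ lies in $\operatorname{int}\Delta$ or in the relative interior of a remote edge. So the compact set $\Delta_s$ is disjoint from $D$. Choose $\eta>0$ with
$$\eta<\tfrac12\min(1,\eta_0),\qquad(2+R_\Delta)\eta<\operatorname{dist}(\Delta_s,D).$$
For $L\ge1/\eta_0$, put $M=K_1^2L/\eta$ and
$$k(z)=\max_{\xi\in\Delta}\Big(\xi\cdot z-\frac M2|\xi|^2\Big).$$
The gradient $Dk(z)$ is the nearest-point projection of $z/M$ onto $\Delta$, so it is $1/M$-Lipschitz. Also $h-MR_\Delta^2/2\le k\le h$.

For $\zeta\in B_{r'}(x_0)/\delta_n$ define
$$G_n(\zeta)=\min_{y\in\mathcal B_n}\big(f_n(y)+k(\zeta-\Phi(y))\big).$$
Then $G_n$ is $R_\Delta$-Lipschitz. For fixed $L$, $\delta_nG_n(\cdot/\delta_n)\to\bar G$ uniformly. For large $n$, uniformly in $\zeta$, we also have:

* every minimizer $y$ satisfies $\bar B_L(y)\subset\mathcal B_n$, because rescaled minimizers accumulate only at minimizers from Step 1;
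* there is $y_\zeta\in\mathcal B_n$ with $\Phi(y_\zeta)=\zeta$, by Brouwer's theorem applied to $y\mapsto\zeta+y-\Phi(y)$ on $\mathcal B_n$.

Let $G_n$ be differentiable at $\zeta$, and let $y$ be a minimizer. Then
$$\xi:=DG_n(\zeta)=Dk(\zeta-\Phi(y))\in\Delta.$$
Minimality and the Lipschitz bound on $Dk$ give
$$\min_{\bar B_L(y)}(f_n-\xi\cdot\Phi)\ge(f_n-\xi\cdot\Phi)(y)-\eta L.\tag{12}$$
Since $\eta+sK_1<\eta_0$, for large $n$ the point $\xi$ is not within distance $s$ of a blocked edge. So either $\operatorname{dist}(\xi,E)<s$, in which case
$$e_E\cdot DG_n(\zeta)\ge h(e_E)-s,\tag{13}$$
or $\xi\in\Delta_s$. In the second case call $\zeta$ *exceptional*.

**Step 3: exceptional shifts come from atypical windows.** Call a point *$(L,\eta)$-bad* if $f_n$ is not $(L,\eta)$-flat there, or if it is not $(L,\eta)$-regular for $\Phi$. We claim that every exceptional $\zeta$ is within $MR_\Delta$ of the image under $\Phi$ of a bad point of $\mathcal B_n$.

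Suppose first that $\xi\in\operatorname{int}\Delta$. Then $\zeta-\Phi(y)=M\xi$, so it suffices to show that $y$ is bad. If it is not, let $q\in D$ be a slope witnessing flatness at $y$. Moving a distance $L$ from $y$ in the direction $\xi-q$ decreases $f_n-\xi\cdot\Phi$ by at least
$$|q-\xi|L-(1+R_\Delta)\eta L>\eta L.$$
This contradicts (12).

Suppose next that $\xi$ is in the relative interior of a remote edge with normal $e$. Then $z:=\zeta-\Phi(y)=M\xi+te$ for some $t\ge0$. Hence $|z|\ge4KM\ge L$ and
$$k(z)=\tfrac M2|\xi|^2+t\,\xi\cdot e>2K|z|.$$
Comparing $y$ with $y_\zeta$ and using $k(0)\le0$ gives $k(z)\le K|y-y_\zeta|$. Thus
$$|y-y_\zeta|>2|\Phi(y)-\Phi(y_\zeta)|\ge L.$$
Since $\eta<1/2$, the point $y_\zeta$ is not $(L,\eta)$-regular for $\Phi$. As $\Phi(y_\zeta)=\zeta$, the claim follows.

**Step 4: averaging over shifts.** By the triangle inequality, every point within distance $L$ of an $(L,\eta)$-bad point is $(2L,\eta/4)$-bad. Take a maximal $2L$-separated family $(y_i)$ of $(L,\eta)$-bad points of $\mathcal B_n$. The balls $B_L(y_i)$ are disjoint and consist of $(2L,\eta/4)$-bad points.

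By Step 3, the exceptional set $\mathcal E_n$ is covered by the closed balls with centres $\Phi(y_i)$ and radius $MR_\Delta+2K_1L=C_1L$. The constant $C_1$ does not depend on $L$ or $n$. Hence
$$|\mathcal E_n|\le C_1^2\,\big|\{y\in\mathcal B_n+B_L:\ y\text{ is }(2L,\eta/4)\text{-bad}\}\big|.$$
By (9) and the regularity of $\Phi$, the quantity $\epsilon(L)=\limsup_n\delta_n^2|\mathcal E_n|$ tends to $0$ as $L\to\infty$.

Let $0\le\varphi\le1$ be a test function supported in $B_{r'}(x_0)$. The rescaled gradients of $G_n$ converge weakly to $D\bar G$, so (13) gives
$$\int\varphi\,\big(e_E\cdot D\bar G-h(e_E)+s\big)\ge-2R_\Delta\,\epsilon(L).$$
Let $L\to\infty$ and then $s\to0$. This proves (11). ∎

## 5. Proof of Theorem C

We return to the setting of Section 3. Suppose, for a contradiction, that $\mu^+>\mu^-$.

Call a Lipschitz function $W$ *$\eta$-low* if
$$\min_{\bar B_L(y)}(f_\delta-W)\le(f_\delta-W)(y)-\eta L$$
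whenever $L\ge1/\eta$ and $-\delta v_\delta\ge\mu^+-\eta$ on $B_L(y)$. Call it *$\eta$-high* if
$$\max_{\bar B_L(y)}(f_\delta-W)\ge(f_\delta-W)(y)+\eta L$$
whenever $L\ge1/\eta$ and $-\delta v_\delta\le\mu^-+\eta$ on $B_L(y)$. Both properties persist when $\eta$ decreases. They are also stable in the following sense.

**(P)** Adding an $\eta/2$-Lipschitz function to an $\eta$-low function gives an $\eta/2$-low function. The same holds for high functions.

**Lemma 8.** *For each $q\in D$ there are a positive multiple $\tilde q$ of $q$ and $\kappa>0$ with the following property. For every $\Theta\ge1$ there are $\eta>0$ and a regular function $w$ with slope $\tilde q$, such that $\theta w$ is $\eta$-low for $0\le\theta\le1+\kappa$ and $\eta$-high for $1\le\theta\le\Theta$.*

*Proof.* By (7), the fixed environment $\omega$ has correctors $w_j$ with slopes $q_j\to q$ and levels $\nu_j\to\nu\in[\mu^-,\mu^+]$. Call a compact interval $J\subset[0,\infty)$ *low* if there is $\eta>0$ such that $\theta w_j$ is $\eta$-low for all $\theta\in J$ and all large $j$. Define *high* intervals in the same way.

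By (H2), multiplication by $\theta\in[0,1]$ turns a subsolution of $F\le\nu_j$ into a subsolution of $F\le\theta\nu_j$. Multiplication by $\theta\ge1$ turns a supersolution of $F\ge\nu_j$ into a supersolution of $F\ge\theta\nu_j$. Since $\nu>0$, Lemma 3 shows that $[0,b]$ is low for every $b<1$, and that $[b,b']$ is high whenever $1<b<b'$.

If $\nu<\mu^+$, Lemma 3 shows that $[0,1]$ is low. By (P), $[0,b]$ is then low for some $b>1$.

Otherwise $\nu>\mu^-$, and Lemma 3 shows that every interval $[1,b']$ is high. By (P), $[b,1]$ is then high for some $b<1$.

In both cases there are $0<\theta_0<\theta_1$ such that $[0,\theta_1]$ is low and every interval $[\theta_0,b']$ is high. Put $\tilde q=\theta_0q$ and $\kappa=\theta_1/\theta_0-1$. Given $\Theta$, property (P) shows that
$$w=\theta_0\big(w_j+(q-q_j)\cdot x\big)$$
works for large $j$. ∎

We will use the following observation. Given $\eta$, put $r=\eta/(8K)$. Suppose $\ell$ is a limit as in (8) and $\ell(x_0)>\mu^+-\eta/4$. Since $\ell$ is $2K$-Lipschitz, for large $n$ we have
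$$-\delta_nv_{\delta_n}\ge\mu^+-\eta\quad\text{on }B_{2r}(x_0)/\delta_n.\tag{14}$$
The symmetric statement holds near $\mu^-$.

**Case 1: $p$ is a positive multiple of some $q\in D$.** Write $p=\theta\tilde q$, and apply Lemma 8 with $\Theta=\max(1,\theta)$. Then $\theta w$ has slope $p$ and is $\eta$-low or $\eta$-high.

Suppose it is $\eta$-low. Choose $\ell$ and $x_0$ with $\ell(x_0)>\mu^+-\min(\eta/4,\eta r)$. Apply the definition of low with $y=x_0/\delta_n$ and $L=r/\delta_n$, and pass to the limit. We obtain
$$\max_{\bar B_r(x_0)}\ell\ge\ell(x_0)+\eta r>\mu^+,$$
which is impossible. If $\theta w$ is $\eta$-high, the same argument gives a value of $\ell$ below $\mu^-$.

**Case 2: $p$ is not such a multiple.** By Lemma 6, the directions of the points of $D$ form a nonempty compact subset of $S^1$. The direction of $p$ lies in a complementary open arc.

This arc is shorter than $\pi$. Otherwise some open half-plane bounded by a line through $0$ would contain $p$ and miss $D$, contradicting $p\in\operatorname{conv}D$. So there are linearly independent $q_1,q_2\in D$ spanning an open sector that contains $p$ and misses $D$.

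Take $\tilde q_1,\tilde q_2$ and a common $\kappa$ from Lemma 8. Write $p=\alpha_1\tilde q_1+\alpha_2\tilde q_2$ with $\alpha_i>0$. Choose $\Theta>\max(1,\alpha_1+\alpha_2)$ so large that the line through $\Theta\tilde q_1$ and $\Theta\tilde q_2$ is at distance more than $4K$ from $0$. Let $w_1,w_2$ and a common $\eta$ be given by Lemma 8.

Define $\Phi$ by $\tilde q_i\cdot\Phi=w_i$ for $i=1,2$. Then $\Phi$ is regular with slope the identity, and $\xi\cdot\Phi=\theta w_i$ when $\xi=\theta\tilde q_i$.

*Suppose $\alpha_1+\alpha_2\le1$.* Let $\Delta$ be the triangle with vertices $0$, $(1+\kappa)\tilde q_1$ and $(1+\kappa)\tilde q_2$, and let $E$ be the edge opposite $0$. Its interior contains a ball $B_\rho(p)$ and misses $D$. Let $r=\eta/(8K)$, and let $\tau$ be as in Proposition 7.

Choose $\ell$ and $x_0$ with $\ell(x_0)>\mu^+-\min(\eta/4,\tau)$. Pass to a subsequence satisfying (9) with $R>|x_0|+r$. By (14) and Lemma 8, the two edges through $0$ are blocked, with $\eta_0=\eta$. Proposition 7 gives a point where $\ell>\ell(x_0)+\tau>\mu^+$, which is impossible.

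*Suppose $\alpha_1+\alpha_2>1$.* Consider the trapezoid
$$\Delta'=\{a_1\tilde q_1+a_2\tilde q_2:\ a_i\ge0,\ 1\le a_1+a_2\le\Theta\}.$$
Its interior contains a ball $B_\rho(p)$ and misses $D$. Define $r$ and $\tau$ as before, choose $\ell(x_0)<\mu^-+\min(\eta/4,\tau)$, and again pass to a subsequence satisfying (9).

Apply Proposition 7 to $-f_{\delta_n}$, $-D$, $-\Delta'$ and $-p$, with the same $\Phi$. Take $E$ to be the edge corresponding to $a_1+a_2=1$. The two lateral edges are blocked, because $\theta w_i$ is $\eta$-high for $1\le\theta\le\Theta$. The fourth edge is remote by the choice of $\Theta$. We obtain a point where $\ell<\ell(x_0)-\tau<\mu^-$, which is impossible.

Hence $\mu^+=\mu^-$. All the limits $\ell$ are therefore the same constant, and $-\delta v_\delta(\cdot/\delta)$ converges to it locally uniformly. This constant is a measurable translation-invariant function of $\omega$, so it is deterministic. ∎

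## 6. Proof of Theorem A

The hypothesis and (H2) give $H(0,\cdot)=0$, $H\ge0$, and $H(p,x)\ge|p|\min_{S^1}H_0$ for $|p|\ge1$. By Lemma 4, Theorem C applies to every $p\ne0$, with $K$ uniform for bounded $p$. For $p=0$ we have $v_\delta=0$. We now indicate the dependence on $p$ by a superscript.

**Step 1: all slopes at once.** Fix $\gamma\in(0,1)$ and a bounded set of slopes. Let $\eta$ be given by Lemma 3, with $K'$ large enough for this set. Fix $L>(2+4K)/\eta$. We claim that, for small $\delta$,
$$|p-q|\le\eta/2\quad\Longrightarrow\quad\delta\|v^p_\delta-v^q_\delta\|_\infty\le3\gamma.\tag{15}$$

Suppose instead that $\sup\delta(v^p_\delta-v^q_\delta)>3\gamma$. Choose $y$ where $v^p_\delta-v^q_\delta$ is within $1$ of its supremum. For small $\delta$, (3) and (4) give a number $\mu$ with $F[V^p_\delta]\le\mu$ and $F[V^q_\delta]\ge\mu+\gamma$ on $B_L(y)$. Lemma 3, applied to $f^q_\delta-f^p_\delta$, gives
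$$\eta L\le1+2K+|p-q|L.$$
This contradicts the choice of $L$ and proves (15).

Apply Theorem C to rational $p$. By (15), $\bar H$ extends continuously to $\mathbb R^2$, and on one event of probability one the convergence in Theorem C holds for every $p$. Fix $\omega$ in this event.

**Step 2: the Cauchy problem.** We use Evans' perturbed test function method [E] in a blow-up form.

Approximate $g$ within $\eta$ by a smooth $g_\eta$ with bounded first and second derivatives. The functions $g_\eta\pm(\eta+C_\eta t)$ are barriers for all $\varepsilon\le1$. So $u^\varepsilon$ exists by Perron's method and is unique by Lemma 1. Its half-relaxed limits $u_*$ and $u^*$ lie between the same barriers. By comparison for (2), it suffices to show that $u_*$ is a supersolution and $u^*$ is a subsolution.

Let $\varphi$ be smooth, and let $u_*-\varphi$ have a strict local minimum at $(t_0,x_0)$ with $t_0>0$. Put $a=\varphi_t(t_0,x_0)$ and $p=D\varphi(t_0,x_0)$. The function $\varepsilon v^p_\varepsilon(\cdot/\varepsilon)$ converges locally uniformly to a constant. So, along a sequence $\varepsilon=\varepsilon_n\to0$, the function $u^\varepsilon-\varphi-\varepsilon v^p_\varepsilon(\cdot/\varepsilon)$ attains its minimum over a fixed neighbourhood at points $(t_n,x_n)\to(t_0,x_0)$. Set
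$$U_n(s,y)=\frac{u^\varepsilon(t_n+\varepsilon s,x_n+\varepsilon y)-u^\varepsilon(t_n,x_n)}\varepsilon,\qquad W_n(s,y)=as+V^p_\varepsilon\Big(\frac{x_n}\varepsilon+y\Big)-V^p_\varepsilon\Big(\frac{x_n}\varepsilon\Big).$$
Both functions vanish at the origin. In the environment $\tau_{x_n/\varepsilon}\omega$ they satisfy
$$\partial_sU_n+F[U_n]=0,\qquad\partial_sW_n+F[W_n]=a+\bar H(p)+o(1),\qquad U_n\ge W_n-o(1),$$
with errors that vanish locally uniformly.

Pass to a subsequence along which the environments and the Lipschitz envelopes of $W_n$ converge. Let $U$ be the lower half-relaxed limit of $U_n$, and $W$ the upper half-relaxed limit of $W_n$. By (4), $W(s,x)-U(s,y)\le C(1+|x-y|)$. Also $W(0,0)\ge0\ge U(0,0)$. Lemma 2 gives $a+\bar H(p)\ge0$, as required. The argument for $u^*$ is symmetric. ∎

## 7. Proof of Theorem B

Let $0\le\chi\le1$ be a smooth function that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. Define
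$$H_R=\chi(p/R)H+(1-\chi(p/R))G\quad\text{for }|p|\le2R,\qquad H_R=G(\pm2R)\quad\text{for }\pm p\ge2R.$$

**Step 1: the equation with $H_R$ homogenizes.** There is $C_R$ with $H_R-p\,\partial_pH_R\le C_R$. Regard $(t,x)$ as a point of the plane. The planar coefficients
$$\tilde\sigma=\operatorname{diag}(0,\sigma),\qquad\tilde H\big((\lambda,p),(t,x)\big)=\lambda+H_R(p,t,x)-C_R$$
then satisfy (H1) and (H2).

Fix $\lambda$ so large that $\tilde H((\lambda,p),\cdot)\ge1$ for all $p$. After adding the constant $(\lambda-C_R)/\delta$ to the unknown, problem (3) at slope $(\lambda,p)$ becomes
$$\delta v+v_t-\sigma^2v_{xx}+H_R(p+v_x,t,x)=0\quad\text{in }\mathbb R^2.\tag{16}$$

We verify (4). Let $V=px+v$ and $N>\max(2R,|p|)$. We first show that $V$ is $N$-Lipschitz in $x$. Otherwise there is $b>0$ such that, for all small $\beta$,
$$V(t,x)-V(t,y)-N|x-y|-\beta\langle(t,x)\rangle$$
has a maximum of size at least $b$. At the maximum $x\ne y$, so the term $N|x-y|$ is locally linear. Moreover, $H_R$ is constant for slopes near $N$ and for slopes near $-N$. The theorem on sums therefore gives
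$$\delta b\le\delta\big(v(t,x)-v(t,y)\big)\le C\beta,$$
which is false for small $\beta$. The same argument, with the penalty $\eta/(T-t)$, shows that solutions of the Cauchy problem for $H_R$ with $2R$-Lipschitz data remain $2R$-Lipschitz in $x$.

Both $\delta v$ and $H_R$ are bounded independently of $\delta$. Comparison with $V(t_0,x_0)\pm\big(N\langle x-x_0\rangle+C(t-t_0)\big)$ now gives
$$|V(t,x_0)-V(t_0,x_0)|\le N+C|t-t_0|.$$
This proves (4), uniformly for bounded $p$.

By Theorem C and the proof of (15), there is a continuous $\bar H_R$ such that, almost surely and for all $p$, the solutions of (16) satisfy $-\delta v(\cdot/\delta)\to\bar H_R(p)$ locally uniformly.

Step 2 of Section 6 now applies, with the perturbation $\varepsilon v(t/\varepsilon,x/\varepsilon)$ for $\delta=\varepsilon$, and with
$$W_n(s,y)=as+V(t_n/\varepsilon+s,\,x_n/\varepsilon+y)-V(t_n/\varepsilon,\,x_n/\varepsilon).$$
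So the solutions $z_R^\varepsilon$ of the Cauchy problem for $H_R$ converge to those of (2) with Hamiltonian $\bar H_R$. We take $R\in\mathbb N$, so that one event of probability one serves for all $R$.

**Step 2: removing the truncation.** First let $g$ be smooth, with $g'$ and $g''$ bounded. Constants $C_g$ below depend on these bounds, but not on $R$, $s$ or $\varepsilon\le1$.

Let $0<s<1/2$, $\theta=1\pm s$ and $c'=2^{-\gamma-1}c$. Suppressing $(t,x)$, we have
$$H(\theta r)-\theta H(r)=\theta\int_1^\theta(pH_p-H)(\varsigma r)\,\frac{d\varsigma}{\varsigma^2}.$$
Hence $\pm(H(\theta r)-\theta H(r))\ge s(2c'|r|^\gamma-C)$. The bound on $H_p$ and Young's inequality then give, for $|b|\le\|g'\|_\infty$,
$$\pm\big(H(\theta r+(1-\theta)b)-\theta H(r)\big)\ge s\big(c'|r|^\gamma-C_g\big).\tag{17}$$

For all sufficiently large $R$, depending on $s$, we have $R\ge\|g'\|_\infty$ and
$$|H(r)-H_R(r)|\le\tfrac12sc'|r|^\gamma\quad\text{for }|r|\le2R.$$
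Since $z_R^\varepsilon$ is $2R$-Lipschitz in $x$, (17) shows that, after enlarging $C_g$,
$$Z_R^\pm=(1\pm s)z_R^\varepsilon\mp sg\pm C_gst$$
are respectively a supersolution and a subsolution of the original equation. Both are Lipschitz in $x$ and have initial value $g$.

Since $H_R(g')=H(g')$, we also have $|z_R^\varepsilon-g|\le C_gt$, and hence $|Z_R^\pm-z_R^\varepsilon|\le C_gst$. Lemma 1 gives $Z_R^-\le Z_{R'}^+$ for all large $R,R'$. Therefore
$$|z_R^\varepsilon-z_{R'}^\varepsilon|\le C_gst.\tag{18}$$

So $z_R^\varepsilon$ converges as $R\to\infty$, uniformly in $\varepsilon$, in $x$ and in bounded $t$. By stability, the limit $u^\varepsilon$ solves the original problem. By Lemma 1, every solution lies between $Z_R^-$ and $Z_R^+$, so it equals $u^\varepsilon$.

Taking $g=px$ in (18) and letting $\varepsilon\to0$ shows that $\bar H_R$ converges locally uniformly to a continuous function $\bar H$. Since (18) is uniform in $\varepsilon$, we may exchange the limits in $R$ and $\varepsilon$. By stability, $u^\varepsilon$ converges to the solution of (2).

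Finally, approximate a uniformly continuous $g$ uniformly by smooth data as above. The truncated and effective solution operators are nonexpansive in the supremum norm, so existence and convergence pass to the limit. Uniqueness follows from the barriers $Z_R^\pm$, shifted by the approximation error. ∎
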